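# Lagrangian lifts of tropical varieties, spin structures and oriented matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hicks conjectured that every tropical subvariety of $\mathbb R^n$ has a geometric Lagrangian lift to $(\mathbb C^*)^n$. We disprove this conjecture and identify the obstruction. For $n\ge3$, every smooth tropical variety, of any dimension and codimension, has embedded graded Lagrangian lifts. These can be chosen spin if and only if the variety has a real phase structure. In particular, the Bergman fan of a matroid has spin lifts exactly when the matroid is orientable. We also construct a singular tropical fan of weight one with no oriented lift, even an immersed one.

## 1. Introduction

### 1.1 The problem

Let $N=\mathbb Z^n$, $\bar N=N/2N$ and $T=\operatorname{Hom}(N,\mathbb R/\mathbb Z)$. Give $X=N_{\mathbb R}\times T\cong(\mathbb C^*)^n$ the symplectic form $d\lambda$, where $\lambda=\sum x_j\,d\theta_j$. Let $\pi:X\to N_{\mathbb R}$ be the projection.

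A *tropical variety* $V\subset N_{\mathbb R}$ is a finite balanced rational polyhedral complex of pure dimension $k$, with positive integer weights $w_\sigma$ on its facets. We assume $1\le k\le n-1$. Let $V'$ be its $(k-1)$-skeleton and $U_\varepsilon$ the closed $\varepsilon$-neighbourhood of $V'$.

For a cell $\sigma$, let $N_\sigma\subset N$ be its tangent lattice, $\bar N_\sigma\subset\bar N$ the reduction mod 2, and $T_\sigma\subset T$ the annihilator of $N_\sigma$. For a facet, let $F_\sigma$ be a union of $w_\sigma$ disjoint translates of $T_\sigma$, with $F_\sigma=T_\sigma$ if $w_\sigma=1$.

The *standard piece* $\sigma^\circ\times F_\sigma$ is Lagrangian. We orient it by the frame $(v_1,\dots,v_k,v_{k+1}^*,\dots,v_n^*)$, where $v_1,\dots,v_n$ is a positive basis of $N$ whose first $k$ vectors span $N_\sigma$.

**Definition.** An *$\varepsilon$-lift* of $V$ is a proper Lagrangian immersion $f:L\to X$ of an oriented manifold which, over $N_{\mathbb R}\setminus U_\varepsilon$, is an orientation-preserving diffeomorphism onto the union of the standard pieces.

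A *grading* of an oriented Lagrangian is a continuous real function $\varphi$ such that $e^{-i\pi\varphi}\bigwedge_j(dx_j+i\,d\theta_j)$ restricts to a positive volume form. A lift is *graded* if it has a grading equal to $(n-k)/2$ over $N_{\mathbb R}\setminus U_\varepsilon$.

Hicks [H2, Definition 3.0.2] defines a *geometric Lagrangian lift* of a weight-one complex. It is a family of embedded, graded, spin $\varepsilon$-lifts, one for each $\varepsilon>0$, subject to further conditions (Hamiltonian isotopy and admissibility at infinity). In [H2, §1.1] he conjectures that every tropical subvariety has one. Earlier, in the remark following [Mi, Theorem 1], Mikhalkin expressed the expectation that Lagrangian realizability extends from curves to more general tropical varieties.

### 1.2 Previous results

Lifts of trivalent tropical curves were constructed by Matessi [M1], Mikhalkin [Mi] and Mak–Ruddat [MR], and in graded form by Sheridan–Smith [SS]. Matessi [M2] lifted smooth hypersurfaces in $\mathbb R^3$ by gluing Lagrangian pairs of pants. Hicks [H1, H2] treated smooth hypersurfaces in all dimensions, and Li [Li] constructed special Lagrangian pairs of pants.

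To my knowledge there was no general existence theorem for $2\le k\le n-2$, and no tropical variety was known to lack a geometric lift.

### 1.3 New results

The *Bergman fan* of a loopless matroid on a set $E$ lies in $\mathbb R^E/\mathbb R(1,\dots,1)$. Its cones are spanned by the indicator vectors $e_F$ of chains of proper nonempty flats. We call $V$ *smooth* if its weights are 1 and each tangent cone is, in suitable integral coordinates, the support of a Bergman fan.

Following Rau–Renaudineau–Shaw [RRS], a *real phase structure* on $V$ assigns to each facet $\sigma$ a coset $\mathcal E(\sigma)\subset\bar N$ of $\bar N_\sigma$, subject to one condition. For each $(k-1)$-cell $\tau$, every point of $\bar N$ must lie in $\mathcal E(\sigma)$ for an even number of facets $\sigma\supset\tau$.

**Theorem A.** *Let $n\ge3$ and let $V\subset\mathbb R^n$ be smooth. The following are equivalent.*

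1. *$V$ has a real phase structure.*
2. *For every $\varepsilon>0$, $V$ has an embedded, graded, spin $\varepsilon$-lift.*
3. *For every $\varepsilon>0$, $V$ has an immersed spin $\varepsilon$-lift.*

Real phase structures on a Bergman fan correspond bijectively to orientations of the matroid [RRS, Theorem 1.1]. This gives the first sentence of the next statement. The examples are verified directly in §3.

**Corollary B.** *The Bergman fan of a matroid, in $\mathbb R^n$ with $n\ge 3$, has spin $\varepsilon$-lifts for all $\varepsilon$ if and only if the matroid is orientable. Hicks's conjecture fails for the Bergman fan of the Fano matroid, a smooth surface in $\mathbb R^6$. It also fails for a smooth trivalent curve of genus 8 in $\mathbb R^6$.*

Thus spin liftability neither implies nor follows from algebraic realizability. The MacLane matroid is realizable over $\mathbb C$ but is not orientable. The Vámos matroid is orientable but is realizable over no field [BL].

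Without the spin condition, smooth varieties always lift. Let $V^+$ denote the one-point compactification of $V$.

**Theorem C.** *Let $n\ge3$, and suppose that*
$$\tilde H_j(V^+;\mathbb Z)=0\quad\text{for } j\le k-2. \tag{$*$}$$
*Then $V$ has an embedded graded $\varepsilon$-lift for every $\varepsilon>0$. It also has a smooth family $f_\varepsilon:L\to X$ of immersed graded $\varepsilon$-lifts, with $L$ and the class $[f_\varepsilon^*\lambda]$ independent of $\varepsilon$.*

*Condition $(*)$ holds for every smooth tropical variety, and for every tropical variety of dimension at most two.*

Some hypothesis is necessary, so deleting the word "spin" does not repair the conjecture.

**Theorem D.** *There is a seven-dimensional unimodular tropical fan, with all weights one, that has no immersed $\varepsilon$-lift for small $\varepsilon$.*

The embedded lifts in Theorems A and C may have infinite topological type at infinity. I do not claim that they are admissible, or Hamiltonian isotopic as $\varepsilon$ varies. The non-existence results assume nothing at infinity beyond properness.

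### 1.4 Method

Like Matessi [M1, M2], we build a singular lift, joining the standard pieces by pairs of pants, and then smooth it. The new observation is that spin structures on his two-dimensional pair of pants correspond to triangles in $\mathbb F_2^2$. These triangles are exactly the real phase structures on a tropical line.

Over deeper strata we use bordism in place of explicit models, as in Thom's treatment of the Steenrod problem [T]. The smoothing uses the h-principles of Gromov and of Eliashberg–Murphy.

## 2. A spin lift determines a real phase structure

We use a standard property of smooth $V$: the transversal fan of each cell $\tau$, in $(N/N_\tau)_{\mathbb R}$, again has the support of a Bergman fan. Indeed, lineality spaces split off, and a product of Bergman fans is the Bergman fan of a parallel connection.

In particular, let $\tau$ be a $(k-1)$-cell with adjacent facets $\sigma_1,\dots,\sigma_m$. Their primitive directions $v_1,\dots,v_m\in N/N_\tau$ sum to zero, and any $m-1$ of them are part of a basis. Cosets of $\bar N_{\sigma_i}$ correspond to affine lines with direction $\bar v_i$ in
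$$H=\bar N/\bar N_\tau .$$

**Lemma 1.** *Let $\ell_i\subset H$ be an affine line with direction $\bar v_i$, for $1\le i\le m$. Suppose that*
$$\sum_{i}\sum_{y\in\ell_i}q(y)=0\tag{1}$$
*for every polynomial function $q:H\to\mathbb F_2$ of degree at most 3. Then, after reordering, there are points $z_0,z_1,\dots,z_m=z_0$ with $\ell_i=\{z_{i-1},z_i\}$. In particular, every point of $H$ lies on an even number of the lines.*

*Proof.* The hypothesis is translation invariant, so assume $\ell_m=\{0,\bar v_m\}$. Extend $\bar v_1,\dots,\bar v_{m-1}$ to a basis, with coordinates $y_1,y_2,\dots$. For $i<m$ and $j\ne i$, let $a_{ij}$ be the constant value of $y_j$ on $\ell_i$.

Taking $q=y_iy_j$ with $i<m\le j$ gives $a_{ij}=0$. For distinct $i,j,l<m$, the functions $y_iy_j$ and $y_iy_jy_l$ give
$$a_{ij}+a_{ji}=1,\qquad a_{ij}a_{il}+a_{ji}a_{jl}+a_{li}a_{lj}=1.$$
So the relation $a_{ij}=1$ is a tournament on $\{1,\dots,m-1\}$ with no cyclic triple. It is therefore a total order. Reorder so that $a_{ij}=1$ exactly when $j<i$, and put $z_i=\bar v_1+\dots+\bar v_i$. ∎

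**Proposition 2.** *If $V$ is smooth and has a spin $\varepsilon$-lift for sufficiently small $\varepsilon$, then $V$ has a real phase structure.*

*Proof.* For each $(k-1)$-cell $\tau$, choose a small round $(n-k+1)$-disc $D_\tau$, centred at a point of $\tau^\circ$ and orthogonal to $\tau$. It meets $V$ in one radius for each adjacent facet. For each facet $\sigma$, choose a compact convex set $C_\sigma\subset\sigma^\circ$ whose relative interior contains all the points $\partial D_\tau\cap\sigma$. Take $\varepsilon$ so small that $U_\varepsilon$ misses every $C_\sigma$ and every $\partial D_\tau$.

Let $f:L\to X$ be an $\varepsilon$-lift with a spin structure. On $C_\sigma\times T_\sigma$, this structure differs from that of a constant frame by a class in
$$H^1(C_\sigma\times T_\sigma;\mathbb F_2)=\bar N/\bar N_\sigma.$$
Let $\mathcal E(\sigma)$ be this coset. Fix $\tau$, and let $\ell_i\subset H$ be the line corresponding to $\mathcal E(\sigma_i)$. By Lemma 1 it suffices to prove (1).

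Translate $D_\tau$ slightly along $\tau$ so that $\pi f$ is transverse to it. Then $W=(\pi f)^{-1}(D_\tau)$ is a compact spin manifold mapping to $T$. Its boundary is $\bigsqcup_iT_{\sigma_i}$. The spin structure on $T_{\sigma_i}$ differs from the translation-invariant one by $\mathcal E(\sigma_i)$.

Put $d=\min(2,n-k)$. Any product of at most three linear functions on $H$ factors through a linear surjection $p:H\to\mathbb F_2^{d+1}$. It is therefore enough to show that $\sum_i|\ell_i\cap p^{-1}(c)|$ is even, for all such $p$ and all $c$. Twisting the spin structure on $W$ by a class in $H^1(T;\mathbb F_2)=\bar N$ translates all the lines. So we may assume $c=0$.

Choose $u_1,\dots,u_s\in N$ whose images form a basis of $\ker p$, where $s=n-k-d$. They define a homomorphism $u:T\to(\mathbb R/\mathbb Z)^s$. The preimage in $W$ of a generic point is a compact spin $(d+1)$-manifold. Let $Y_i$ be the part of its boundary in $T_{\sigma_i}$. Then
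$$\sum_i[Y_i]=0\quad\text{in }\Omega_d^{\rm Spin}=\mathbb Z/2 .$$
On a circle or a 2-torus, the invariant spin structure is the only one that does not bound. We use this to compute $[Y_i]$.

*Suppose $p(\bar v_i)\ne0$.* The $u_j$ are independent mod 2 in the character lattice $N/N_{\sigma_i}$. So $Y_i$ consists of an odd number of translates of a $d$-dimensional subtorus, whose first mod 2 cohomology is $H/(\ker p+\langle\bar v_i\rangle)$. The normal framing given by $u$ is invariant. Hence the spin structure on each translate differs from the invariant one by the image of $\ell_i$ in this quotient. Thus $[Y_i]=1$ exactly when $\ell_i$ meets $\ker p$, and it then does so in one point.

*Suppose $p(\bar v_i)=0$.* The $u_j$ are dependent mod 2 in $N/N_{\sigma_i}$. So $Y_i$ is empty, or consists of an even number of translates with the same spin structure. Hence $[Y_i]=0$. In this case $|\ell_i\cap\ker p|$ is 0 or 2.

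In both cases $[Y_i]=|\ell_i\cap\ker p|$ mod 2, which proves (1). ∎

This proof does not use the Lagrangian condition or the orientation convention. It is unchanged if the tori $T_\sigma$ are replaced by translates.

## 3. Two counterexamples

By Proposition 2, it suffices to show that the examples of Corollary B have no real phase structure. At a $(k-1)$-cell with three adjacent facets, Lemma 1 shows that the three lines of a real phase structure form a triangle. They meet pairwise and have no common point.

### The Fano fan

The rays are spanned by the vectors $e_p$ and $e_l$, for the seven points $p$ and seven lines $l$ of the Fano plane. The facets correspond to flags $p\in l$. Suppose that $\mathcal E(p,l)$ is a real phase structure.

Put $y_{ab}=y_a+y_b$, a function on $\bar N=\mathbb F_2^7/\langle(1,\dots,1)\rangle$. For distinct points $a,b$, let $l'=\{a,b,p\}$ be the line through them. Let $c_{ab}$ be the constant value of $y_{ab}$ on $\mathcal E(p,l')$.

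If $l=\{a,b,d\}$ is a line, the triangle at the ray $e_l$ projects isomorphically to a triangle in $\mathbb F_2^{\,l}/\langle(1,1,1)\rangle$. Its sides are given by $y_{ab}=c_{ab}$, $y_{bd}=c_{bd}$ and $y_{ad}=c_{ad}$. They have no common point, so
$$c_{ab}+c_{bd}+c_{ad}=1\qquad(a,b,d\text{ collinear}).\tag{2}$$

Now let $l$ be a line missing $a$ and $b$. The function $y_{ab}$ is constant on each of the three sets $\mathcal E(\cdot,l)$. These sets meet pairwise, so the three values agree. The line $l$ passes through the third point $p$ of $l'$, and $\mathcal E(p,l)$ meets $\mathcal E(p,l')$. Hence the common value is $c_{ab}$.

Any three non-collinear points are all missed by some line. Since $y_{ab}+y_{bd}+y_{ad}=0$, we obtain
$$c_{ab}+c_{bd}+c_{ad}=0\qquad(a,b,d\text{ not collinear}).\tag{3}$$
Take a line and one further point, and add (2) and (3) over the four triples in this set. Each pair occurs twice, so $0=1$, a contradiction.

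### A trivalent curve

Choose a perfect matching of the points with incident lines. For each flag $p\in l$, write $(x,y)$ for $xe_p+ye_l$. Draw the following tripod in this plane.

- For an unmatched flag, join $(3,2)$ to $(3,0)$ and to $(0,2)$, and add the ray from $(3,2)$ in direction $(1,1)$.
- For a matched flag, join $(1,1)$ to $(3,0)$ and to $(0,2)$, and add the ray from $(1,1)$ in direction $(-1,0)$.

Let $\Gamma$ be the union of the 21 tripods. They meet only at the points $3e_p$ and $2e_l$. To check this outside the fan, note that for $x<0$ the coordinates of $xe_p+e_l$ are maximal exactly on $l\setminus\{p\}$. This set is not a flat, and it determines the flag.

At $3e_p$ the outgoing directions are $e_{l_1}-2e_p,\ e_{l_2},\ e_{l_3}$, where $l_1$ is matched to $p$. At $2e_l$ they are $e_{p_1}-e_l,\ e_{p_2},\ e_{p_3}$, where $p_1$ is matched to $l$. In each case they sum to zero and two of them are part of a basis. The same holds at the centres of the tripods. So $\Gamma$ is a smooth trivalent curve of genus $21-14+1=8$.

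Suppose $\Gamma$ had a real phase structure. The three lines assigned to the tripod of $(p,l)$ form a triangle, so they lie in one coset $\mathcal E(p,l)$ of $\langle\bar e_p,\bar e_l\rangle$. The triangle at $3e_p$ remains a triangle modulo $\bar e_p$. The triangle at $2e_l$ remains a triangle modulo $\bar e_l$. Thus $\mathcal E$ would be a real phase structure on the Fano fan, which is impossible.

In particular, the known Lagrangian lifts of $\Gamma$ are not spin. The statement in [H2, §1.1] that smooth curves are geometrically realizable therefore needs the hypothesis of a real phase structure. That hypothesis is automatic for trees.

## 4. A singular lift built from pairs of pants

### 4.1 The vanishing condition

We use the following theorem of Adiprasito and Björner [AB, Theorem 2.1]. Take a loopless matroid of rank $r\ge2$ on $E$. Give its elements real weights with total zero, such that every proper nonempty subset has nonzero weight. Then the order complex of the proper nonempty flats of positive weight has dimension $r-2$ and is $(r-3)$-connected.

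**Lemma 3.** *Condition $(*)$ holds if $V$ is smooth or if $k\le2$.*

*Proof.* For $k\le2$, the condition asks at most that $V^+$ be connected. This holds because every component of a positive-dimensional tropical variety is unbounded.

For smooth $V$ we follow [AB] and apply stratified Morse theory [GM] to $h(x)=|x-c|^2$, with $c$ generic. There are finitely many critical points. The set $\{h\ge R\}\cup\{\infty\}$ is contractible for large $R$.

Let $R$ decrease past a critical point in a $j$-cell $\tau$. The restriction $h|_\tau$ has a minimum there. So the relative homology is $\tilde H_{*-j-1}(P)$, where $P$ is the part of the transversal fan on which $dh>0$.

If $j=k$, then $P$ is empty. If $j<k$, then $P$ is homotopy equivalent to the complex of positive flats of a matroid of rank $k-j+1$, with generic weights given by $dh$. In both cases the relative homology lies only in degree $k$. Hence $\tilde H_i(V^+)=0$ for $i<k$. ∎

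### 4.2 The pants relation

We consider two tangential structures on a manifold $Y$.

- A *framing* is a stable trivialization of $TY$.
- A *special structure* is an orientation, together with a stable complex trivialization of $TY\otimes\mathbb C$ in which positive frames have positive real determinant.

Each defines a bordism homology theory, which we denote by $\Omega_*$. A framing induces a special structure.

A map $a:Y\to\mathbb R/\mathbb Z=SO(2)$ *twists* a framing, by rotating a trivial rank-two summand. Twisting by $2a$ does not change its homotopy class, because $\pi_1SO=\mathbb Z/2$. No twist changes the homotopy class of the induced special structure, because $SL_2(\mathbb C)$ is simply connected.

Let $S\subset N$ be an oriented primitive sublattice of rank $k$, and let $\mathcal E\subset\bar N$ be a coset of $\bar S$. The annihilator $T_S$ is oriented by the dual-basis rule of §1.1. Twist its invariant framing by a character $a\in N$ with $\bar a\in\mathcal E$. This gives a class
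$$t(S,\mathcal E)\in\Omega_{n-k}(T),$$
independent of the choice of $a$. Reversing the orientation of $S$ changes its sign.

Fix an oriented $(k-1)$-cell $\tau$. For a primitive $v\in N/N_\tau$, and a line $\ell\subset H=\bar N/\bar N_\tau$ with direction $\bar v$, write $t(v,\ell)$ for the class of $\mathbb Zv\oplus N_\tau$ with the corresponding coset.

**Lemma 4.** *Let $u,v$ be part of a basis of $N/N_\tau$, and put $w=-u-v$. If lines $\ell_u,\ell_v,\ell_w$ with these directions form a triangle, then*
$$t(u,\ell_u)+t(v,\ell_v)+t(w,\ell_w)=0$$
*in framed bordism.*

*Proof.* Split $T_\tau=T^2\times T''$, with $u,v$ the coordinates on $T^2$. Let $P\to T^2$ be the projection of Matessi's two-dimensional Lagrangian pair of pants, with its ends trimmed. After a homotopy on collars, its oriented boundary consists of the circles $\ker u$, $\ker v$ and $\ker w$, whose homology classes sum to zero.

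Frame $P$ by viewing it as a sphere minus three discs. Each boundary circle then has the bounding framing. This is the invariant framing twisted by a generating character. Give $T''$ the invariant framing.

The framed bordism $P\times T''\to T$ proves the relation for
$$\ell_u=\{\bar v,\bar w\},\qquad \ell_v=\{\bar u,\bar w\},\qquad \ell_w=\{\bar u,\bar v\}.$$
Every triangle with these directions is a translate of this one. Twisting the whole bordism by $a\in N$ translates all three lines by $\bar a$. ∎

We also need to keep track of the periods of $\lambda$. Let $K=K(\mathbb R,1)$, with $\mathbb R$ discrete, so that homotopy classes of maps to $K$ are real cohomology classes of degree one. A point $x\in N_{\mathbb R}=H^1(T;\mathbb R)$ gives a map $j_x=(\mathrm{id},x):T\to T\times K$.

We treat two cases together.

- **Case I.** $V$ satisfies $(*)$. We use special structures, and choose the cosets $\mathcal E(\sigma)$ arbitrarily.
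- **Case II.** $V$ is smooth and $\mathcal E$ is a real phase structure. We use framings.

Orient each facet, and set
$$\alpha_\sigma=w_\sigma\,(j_x)_*\,t(N_\sigma,\mathcal E(\sigma))\in G:=\Omega_{n-k}(T\times K),\qquad x\in\sigma .$$
The restriction of $x$ to $T_\sigma$ does not depend on $x\in\sigma$. So $\alpha_\sigma$ is well defined. It is represented by $F_\sigma$ with the cohomology class of $\lambda$.

**Lemma 5.** *The chain $\sum_\sigma\alpha_\sigma[\sigma]$ is a cellular cycle of $(V^+,\infty)$ with coefficients in $G$.*

*Proof.* Fix a $(k-1)$-cell $\tau$. We can use one point $x\in\tau$ for all adjacent facets. So it suffices to prove $\sum_i w_{\sigma_i}t(v_i,\ell_i)=0$.

In Case I, $t(v,\ell)=t(v)$ does not depend on $\ell$. We have $t(-v)=-t(v)$. By Lemma 4, $t(u+v)=t(u)+t(v)$ whenever $u,v$ are part of a basis. Let $t'$ be the homomorphism that agrees with $t$ on one basis of $N/N_\tau$. Agreement on a basis is preserved by elementary basis changes. Hence $t=t'$ on all primitive vectors, and the claim follows from balancing.

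In Case II, Lemma 1 gives $\ell_i=\{z_{i-1},z_i\}$ after reordering. Put $s_i=v_1+\dots+v_i$. For $2\le i\le m-1$, Lemma 4 applied to the triangle $z_0,z_{i-1},z_i$ gives
$$t(s_i,\{z_0,z_i\})=t(s_{i-1},\{z_0,z_{i-1}\})+t(v_i,\ell_i).$$
Since $s_{m-1}=-v_m$ and $\{z_0,z_{m-1}\}=\ell_m$, the claim follows by telescoping. ∎

### 4.3 Extending over the deeper strata

**Proposition 6.** *In either case there are an $n$-manifold $L$ with the relevant structure, a proper continuous map $g:L\to V\times T$, and a class $\beta\in H^1(L;\mathbb R)$, with the following properties on $L^\circ=(\pi g)^{-1}(V\setminus V')$.*

- *$g$ maps $L^\circ$ by an orientation-preserving diffeomorphism onto $\bigsqcup_\sigma\sigma^\circ\times F_\sigma$.*
- *The special structure on $L^\circ$ is homotopic to that given by constant frames.*
- *$\beta|_{L^\circ}=[g^*\lambda]$.*

*Proof.* The open cells of $V$ and the point $\infty$ make $V^+$ a finite CW complex. Consider the reduced Atiyah–Hirzebruch spectral sequence of $V^+$ for the homology theory $\Omega_*(-\times T\times K)$. By $(*)$ and universal coefficients, $E^2_{p,q}=0$ for $p\le k-2$. Hence the cycle of Lemma 5, an element of $E^2_{k,n-k}$, survives.

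We obtain a closed structured $n$-manifold $Y$ and a map $Y\to V^+\times T\times K$. Its transverse fibre $F'_\sigma$ over an interior point $b_\sigma$ of each facet represents $\alpha_\sigma$. After a homotopy, the part of $Y$ over a small disc $D_\sigma$ about $b_\sigma$ is $D_\sigma\times F'_\sigma$, with the product structure and the product map.

Choose a structured bordism $B_\sigma$ over $T\times K$ from $F'_\sigma$ to $F_\sigma$. Replace $D_\sigma\times F'_\sigma$ by the rest of the boundary of $D_\sigma\times B_\sigma$, namely
$$(\partial D_\sigma\times B_\sigma)\cup(D_\sigma\times F_\sigma).$$
Map the second piece to the concentric disc $D'_\sigma$ of half the radius, and the first piece to the surrounding annulus. The structure and the map to $T\times K$ extend. The part of the new manifold over $\operatorname{int}D'_\sigma$ is now $\operatorname{int}D'_\sigma\times F_\sigma$.

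Compose with the following self-map of $V^+$. It fixes $V'\cup\{\infty\}$. It maps $\operatorname{int}D'_\sigma$ onto $\sigma^\circ$ by a diffeomorphism preserving the rays from $b_\sigma$. It sends the rest of each ray to the point where the ray leaves $\sigma$, or to $\infty$ if there is none.

Let $L$ be the complement of the preimage of $\infty$. The resulting map $g:L\to V\times T$ is proper, since we started from a compact manifold. The map to $K$ gives $\beta$. The three properties hold by construction. ∎

## 5. Smoothing to a Lagrangian immersion

We use Gromov's h-principle for Legendrian immersions into $(X\times\mathbb R,\,dz-\lambda)$ [EMi, Chapter 16]. A *formal solution* is a map, covered by a fibrewise injective bundle map from the tangent bundle to $TX$ with Lagrangian image. The theorem says that any formal solution is homotopic to a genuine one, by a homotopy that moves the underlying map arbitrarily little. It holds relative to a subpolyhedron near which the solution is already genuine, and with parameters.

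Let $\eta$ be a closed 1-form on $L$. The same theorem then applies to pairs $(f,z)$, with $f:L\to X$ an immersion and
$$f^*\lambda=\eta+dz.\tag{4}$$
Indeed, on a ball where $\eta=dh$, equation (4) says that $(f,z+h)$ is Legendrian. One applies the relative theorem simplex by simplex in a locally finite triangulation.

**Proposition 7.** *The manifold $L$ of Proposition 6 has a smooth family of graded immersed $\varepsilon$-lifts $f_\varepsilon$ with $[f_\varepsilon^*\lambda]=\beta$. All multiple points of $f_\varepsilon$ lie over the interior of $U_\varepsilon$.*

*Proof.* A lift for one value of $\varepsilon$ is a lift for all larger values, so we only consider small $\varepsilon$. Define a closed subset of $L$ by
$$A_\varepsilon=\bigsqcup_\sigma\{x\in\sigma:\operatorname{dist}(x,\partial\sigma)\ge\varepsilon/2\}\times F_\sigma\subset L^\circ .$$
Choose a closed form $\eta$ in the class $\beta$ that equals $g^*\lambda$ near $A_\varepsilon$.

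Multiply the stable trivialization of $TL\otimes\mathbb C$ by a constant matrix of determinant $i^{n-k}$. By Proposition 6 we can deform it, keeping the phase of its determinant fixed, until it equals the stabilization of $dg\otimes\mathbb C$ near $A_\varepsilon$.

The space $SU(n+r)/SU(n)$ is $2n$-connected. So we can destabilize relative to a neighbourhood of $A_\varepsilon$, and obtain an isomorphism $TL\otimes\mathbb C\to g^*TX$. The inclusion of the Lagrangian frames into $GL_n(\mathbb C)$ is a homotopy equivalence. We therefore get a formal solution covering $g$ that is genuine near $A_\varepsilon$. Its phase has a real lift equal to $(n-k)/2$ there.

The h-principle gives a solution $f$ of (4), equal to $g$ near $A_\varepsilon$ and everywhere within $\varepsilon/4$ of $g$. This is a proper Lagrangian immersion. The formal homotopy carries the lift of the phase to a grading. Since $\pi g(L\setminus A_\varepsilon)\subset U_{\varepsilon/2}$, the map $f$ is an $\varepsilon$-lift. Its multiple points lie over the interior of $U_\varepsilon$, because $g$ is injective on $A_\varepsilon$.

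It remains to construct the family. The set $A_{\varepsilon/2}$ deformation retracts onto $A_\varepsilon$. We can therefore obtain the formal solution for $\varepsilon/2$ from that for $\varepsilon$ by a homotopy fixed near $A_\varepsilon$. Likewise, the two forms $\eta$ can be chosen to differ by $dh$, with $h=0$ near $A_\varepsilon$.

The one-parameter relative h-principle then joins the two immersions through $\varepsilon$-lifts with class $\beta$, all within distance less than $\varepsilon/2$ of $g$. Do this for $\varepsilon=2^{-j}$, for all large $j$. Traverse the $j$-th path as the parameter decreases from $2^{-j+1}$ to $2^{-j}$. ∎

## 6. Removing double points while keeping the grading

Polterovich surgery [P] removes a transverse double point by attaching a 1-handle. For two graded sheets of dimension $d$, the Floer indices in the two orders sum to $d$. If one of them is 1, the corresponding surgery is graded compatibly with both sheets [S, Lemma 2.13].

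Our double points may have any index, so we need the following lemma.

**Lemma 8.** *Let $n\ge3$, and let $P_0,P_1\subset\mathbb C^n$ be transverse linear Lagrangian subspaces with arbitrary gradings. There is a properly embedded, graded, spin Lagrangian that equals $P_0\cup P_1$, with its gradings, outside a compact set.*

We use this theorem of Eliashberg and Murphy [EMu, Theorem 2.3].

> Let $Z$ be a simply connected Liouville manifold of dimension $2n\ge6$ with a negative end. Let $f:C\to Z$ be a proper, exact, self-transverse Lagrangian immersion of a connected manifold, with finitely many double points. Suppose that at the negative end $f$ is cylindrical over a connected loose Legendrian, and that $I(f)=0$. If $n=3$, suppose also that $Z\setminus f(C)$ has infinite Gromov width. Then a compactly supported Hamiltonian regular homotopy takes $f$ to an embedding.

For oriented $C$, the index $I(f)$ is the signed number of double points if $n$ is even. It is their number mod 2 if $n$ is odd.

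*Proof of Lemma 8.*

**Step 1: a graded spin filling of a loose sphere.** For $n=3$, such a filling is due to Ekholm–Eliashberg–Murphy–Smith [EEMS]. We use a Morse–Bott family of their model.

Let $\Lambda_0=P_0\cap S^{2n-1}$. Choose a contact chart $J^1\mathbb R^{n-1}$ in which the front of $\Lambda_0$ consists of two sheets joined along a cusp edge. We may assume that over some ball $B$ the sheets are $z=0$ and $z=1$.

Choose a sphere $Q=S^{n-3}\subset B$ with a tubular neighbourhood $Q\times D^2$. Let $b:B\to[0,1]$ be supported in this neighbourhood and equal to $1-|y|^2$ near $Q$, where $y\in D^2$. Require that $b$ have no other critical points in $\{b>0\}$.

Replacing the lower sheet by $z=2b$ gives an embedded Legendrian sphere $\Lambda$. It is the stabilization of $\Lambda_0$ over $\{b\ge1/2\}$, so it is loose; see [Mu] and [CE, §§7.4, 7.7].

The symplectization of the chart is $T^*(\mathbb R_{>0}\times\mathbb R^{n-1})$. In these coordinates, the cone over a sheet $z(x)$ is the graph of $d(t\,z(x))$.

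Choose a nondecreasing function $u(t)$, equal to $0$ for small $t$ and to $2t$ for large $t$. Require that $u'=1$ at exactly one point $t_0$, and that $u''(t_0)>0$. In $P_0$, replace the lower sheet over $\mathbb R_{>0}\times B$ by the graph of $d(u(t)b(x))$. The result is an immersed Lagrangian $\mathbb R^n$, conical over $\Lambda$ at infinity.

Its double points are the critical points of
$$\Delta(t,x)=t-u(t)b(x).$$
These form the set $\{t_0\}\times Q$. Near this set, the two sheets are the product of the zero section of $T^*Q$ with two transverse sheets in $T^*\mathbb R^3$. The Hessian of $\Delta$ in the variables $(t,y)$ has Morse index 1.

The Maslov potentials of the sheets differ by one across the cusp. So the Floer indices in $T^*\mathbb R^3$ are $1+1=2$ and $3-2=1$. Perform the graded surgery in $T^*\mathbb R^3$, multiplied by $Q$. We obtain an embedded graded Lagrangian $W$, conical over $\Lambda$ at infinity.

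The manifold $W$ is oriented by its grading. It is obtained from $\mathbb R^n$ by removing two copies of $Q\times D^3$ and inserting $Q\times S^2\times[0,1]$. The spin structures on the two boundary copies of $Q\times S^2$ are both pulled back from $\mathbb R_{>0}\times B$, and the gluing is the identity on $Q$. Since $S^2$ is simply connected, these spin structures match. So $W$ is spin.

**Step 2: an immersed cobordism with $I=0$.** Call a proper, graded, spin Lagrangian immersion into $\mathbb C^n\setminus0$ a *cap* if it is the cone over $\Lambda$ near $0$, and is the graded union $P_0\cup P_1$ near infinity. We perturb caps to be self-transverse, without triple points.

Caps exist. Modify $P_0\setminus0$ by the formula of Step 1, now with $u=2t$ for small $t$ and $u=0$ for large $t$. Add a copy of $P_1$, pushed off the origin by a compactly supported Hamiltonian isotopy. Both components are simply connected and spin, so the given gradings extend.

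We use two operations on caps.

(a) By the relative h-principle, any cap can be replaced by an exact cap in the same formal homotopy class relative to the ends. By the Smale–Hirsch theorem, this preserves $I$. We can also prescribe that two chosen small discs map to transverse graded planes meeting with index 1. To arrange this, first homotope the formal solution near the discs, choosing the paths in $GL_n(\mathbb C)$ to give the required gradings.

(b) After (a), perform graded surgery at the prescribed double point. This attaches an oriented 1-handle along the two discs and removes exactly one double point. The result is still spin, since $n\ge3$.

Use (b) to make the cap connected. If $n$ is odd, one more application, if needed, gives $I=0$.

Suppose $n$ is even. The intersection number of a cap with a push-off, fixed on the ends, is $2I$ plus the relative Euler number of the normal bundle. It depends only on the oriented ends, since $H_n(\mathbb C^n\setminus0)=0$. The normal bundle is isomorphic to the tangent bundle. Hence $2I+s\chi$ is constant under our operations, where the sign $s$ depends only on $n$.

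Operation (b) lowers $\chi$ by 2. We can also raise $\chi$ by 2, by adding an immersed Lagrangian $S^2\times S^{n-2}$ and joining it to the cap by (b). Such an immersion exists and is graded, because this manifold is stably parallelizable and simply connected. So we can again reach $I=0$.

**Step 3: embedding and filling.** Make the cap exact by (a). Its complement contains arbitrarily large balls, so the Eliashberg–Murphy theorem makes it embedded. A compactly supported regular homotopy preserves the domain and carries the grading along, leaving it unchanged on the ends.

Replace the cone near $0$ by a sufficiently small rescaled copy of $W$. Shift the grading of $W$ by an integer so that it matches along the connected sphere $\Lambda$. The result is spin, because $\Lambda$ is simply connected. ∎

### Proof of Theorems A and C

Lemma 3 and Proposition 7, in Case I, give all of Theorem C except embeddedness.

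Perturb $f_\varepsilon$ over the interior of $U_\varepsilon$ so that its only multiple points are transverse double points. By properness, they form a closed discrete set. Choose a locally finite family of disjoint Darboux balls around them, lying over the interior of $U_\varepsilon$, in which the two sheets are linear. In each ball, insert a rescaled copy of the Lagrangian of Lemma 8. This gives an embedded graded $\varepsilon$-lift and proves Theorem C.

In Case II, the manifold $L$ is framed, and hence spin. The inserted pieces are spin, and they are attached along simply connected spheres with compatible orientations. So the embedded lift is spin. This proves $(1)\Rightarrow(2)$ in Theorem A. The implication $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ is Proposition 2. ∎

## 7. A fan with no oriented lift

We prove Theorem D by building a Steenrod operation into a tropical fan. The obstruction is of the kind introduced by Thom [T].

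**The fan.** Take the barycentric subdivision of a triangulation of $\mathbb{CP}^3$. Its vertices $i$ have colours $c(i)\in\{1,\dots,7\}$, and each 6-simplex $s$ has one vertex of each colour. Let $o(s)=\pm1$ record whether the colour order agrees with the orientation. Adjacent 6-simplices have opposite signs.

Let $N$ have an ordered basis consisting of $e_1,\dots,e_7$, followed by two vectors $b_i^+,b_i^-$ for each vertex $i$. For $\delta=\pm1$, put
$$R_i^\delta=\{\delta e_{c(i)}+b_i^\delta,\ -b_i^\delta\}.$$
The two vectors of $R_i^\delta$ sum to $\delta e_{c(i)}$.

A maximal cone of $V$ is specified by:

- a 6-simplex $s$, with vertices $i_1,\dots,i_7$ in colour order;
- signs $\delta_1,\dots,\delta_7$ with product $o(s)$;
- generators $r_c\in R_{i_c}^{\delta_c}$, for $1\le c\le 7$.

Forgetting the $e$-coordinates maps distinct generators to distinct signed basis vectors. It maps each cone isomorphically onto a coordinate orthant. So these cones and their faces form a unimodular fan.

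A codimension-one cone omits one colour $c$ and determines a 5-simplex. This lies in two 6-simplices of opposite signs, with additional vertices $i$ and $i'$. The adjacent maximal cones are therefore obtained by adding one of the four vectors of $R_i^\delta\cup R_{i'}^{-\delta}$, for one value of $\delta$. These vectors sum to $\delta e_c-\delta e_c=0$. So $V$ is balanced with all weights one.

**A map of degree $\pm64$.** Sending the vectors of $R_i^\pm$ to $i$ defines a simplicial map $\rho$ from the link of $V$ to $\mathbb{CP}^3$. Extend it continuously to a neighbourhood of the link in the unit sphere, and then constantly along rays.

Suppose that $f:L\to X$ is an $\varepsilon$-lift with $\varepsilon$ small. Let $Y$ be the preimage under $\pi f$ of a sphere of generic radius near 1. It is a closed oriented $(n-1)$-manifold. The characters $b_i^\pm$ define a map $\theta':T\to(\mathbb R/\mathbb Z)^{n-7}$. Together with $\rho$ they give
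$$\psi:Y\to\mathbb{CP}^3\times(\mathbb R/\mathbb Z)^{n-7}.$$

Take the barycentre of a simplex $s$ with $o(s)=1$, and a generic point of the torus. Since $\rho$ maps the link of $V'$ into the 5-skeleton, for small $\varepsilon$ all preimages of this pair lie in standard pieces $\sigma^\circ\times T_\sigma$, with $\sigma$ above $s$.

If some generator of $\sigma$ is $-b_i^\delta$, then $b_i^\delta$ vanishes on $T_\sigma$. Such a piece contains no preimage.

There remain $2^6$ cones, one for each choice of signs with product 1. For each of them, $r_1,\dots,r_7$ followed by all the $b_i^\pm$ is a basis of $N$ of determinant $\prod_c\delta_c=1$. Thus $\theta'|_{T_\sigma}$ is an isomorphism. Moreover, the standard orientation of $\sigma\times T_\sigma$ is the product of the colour orientation of $\sigma$ and the orientation pulled back by $\theta'$. Each such cone therefore contributes one preimage, always with the same sign. Hence $\deg\psi=\pm64$.

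**The contradiction.** Let $a$ generate $H^2(\mathbb{CP}^3;\mathbb F_3)$, and let $\mu$ be the top class of the torus. The reduced power $\mathcal P^1$ satisfies $\mathcal P^1(a\times\mu)=a^3\times\mu$. Therefore
$$\langle\mathcal P^1\psi^*(a\times\mu),[Y]\rangle=\pm64\ne0\pmod3 .$$

By Wu's formula [MS, §19], the operation $\mathcal P^1$ into the top degree of a closed oriented manifold is multiplication by $\pm p_1$ mod 3. But $TY\oplus\mathbb R=TL|_Y$, and $TL\otimes\mathbb C\cong f^*TX$ is trivial because $f$ is Lagrangian. So $p_1(Y)=0$, a contradiction. This proves Theorem D. ∎
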